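# Low-Error Extractors for Two Sources of Polynomially Small Entropy Rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** A two-source extractor turns two independent weak random strings of length $n$ into almost uniform bits. Explicit extractors are known for very low entropy if the error may be inverse polynomial, while constructions with negligible error have required linear or almost linear entropy. For every $\gamma>0$ we construct a polynomial-time extractor for min-entropy $n^{4/5+\gamma}$, with $n^{\Omega(1)}$ output bits and error $2^{-n^{\Omega(1)}}$. It works for sums of two independent sources, and hence also for affine and interleaved sources. The analysis combines a growth estimate for coset graphs with recursive shortening, a scheme resembling one used earlier to bound the rate of locally recoverable codes.

## I. Introduction

We study deterministic functions that produce almost uniform bits from weakly random binary strings. A random variable has *min-entropy* at least $k$ if it takes no value with probability greater than $2^{-k}$. Logarithms are to the base 2, closeness of distributions is measured in total variation, and $[s]=\{1,\dots,s\}$.

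**Definition 1.** A function $\mathrm{Ext}:\mathbb F_2^n\times\mathbb F_2^n\to\{0,1\}^\sigma$ is a $(k,\varepsilon)$ *two-source extractor* if $\mathrm{Ext}(X,Y)$ is $\varepsilon$-close to uniform whenever $X,Y$ are independent and have min-entropy at least $k$.

We will work with a stronger notion.

**Definition 2.** A function $\mathrm{Ext}:\mathbb F_2^n\to\{0,1\}^\sigma$ is a $(k,\varepsilon)$ *sumset extractor* if $\mathrm{Ext}(X+Y)$ is $\varepsilon$-close to uniform for all such $X,Y$.

Taking the sources $(X,0)$ and $(0,Y)$ shows that a sumset extractor on $\mathbb F_2^{2n}$ is a two-source extractor. It also extracts from affine sources, and from two sources whose bits are interleaved in an unknown order.

The explicit construction of two-source extractors goes back to Chor and Goldreich [2], who showed that the inner product works above entropy rate $k/n=1/2$. Bourgain [3] passed this threshold, and Lewko [4] reached rates near $4/9$. Chattopadhyay and Zuckerman [5] achieved polylogarithmic entropy, and Li [6] achieved $k=O(\log n)$. Sumset extractors for polylogarithmic entropy were given in [7]. The constructions in [5]–[7] have error at least inverse polynomial in $n$. Making the error negligible, i.e., $n^{-\omega(1)}$, as cryptographic applications require, is a well-known problem [5], [8].

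Ben-Sasson and Ron-Zewi [9] proposed to attack this problem by *approximate duality*: two sets with a biased inner product contain large subsets on which the inner product is constant. Their results on exponentially small error assumed the polynomial Freiman–Ruzsa conjecture, since proved by Gowers, Green, Manners and Tao [10]. The work closest to ours is a recent paper of Li [11], which uses approximate duality to obtain exponentially small error at every constant entropy rate. The duality estimates behind this line of work [9], [11], [12] lose at least order $n/\log n$ bits of entropy. To our knowledge, no explicit extractor with negligible error was known for $k=n^{1-c}$ with any constant $c>0$.

In this paper we construct such an extractor.

**Theorem 1.** *Let $0<\gamma<1/5$. There is a polynomial-time computable function $\mathrm{Ext}:\mathbb F_2^n\to\{0,1\}^\sigma$, $\sigma=\Omega(n^{\gamma/10})$, which for all large $n$ is a $(k,\varepsilon)$ sumset extractor with*
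$$k=n^{4/5+\gamma},\qquad \varepsilon=2^{-\Omega(n^{\gamma/10})}.$$

**Corollary 2.** *For every $0<\gamma<1/5$ there is a polynomial-time two-source extractor for min-entropy $n^{4/5+\gamma}$ with $n^{\Omega(1)}$ output bits and error $2^{-n^{\Omega(1)}}$.*

Our analysis resembles in outline the proof of the asymptotic bound of Agarwal, Barg, Hu, Mazumdar and Tamo [1] on linear locally recoverable codes. Their proof joins two arguments. The first, following [13], [14], controls a code through the growth of balls in the coset graph of its dual. The second, following [15], shortens the code on a set of coordinates of small rank and recurses within the same class of codes.

Our argument concerns sources. One source is viewed as the set of columns of a generator matrix, and the other as a set of messages. A bias between them forces slow growth in a coset graph. In [1], slow growth and sets of small rank both come from the local parity checks. We have no such checks, and we show instead that slow growth itself yields a large set of coordinates of small rank. Recursion then reduces arbitrary sources to sources on which a given quadratic map behaves like an affine source.

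The paper is organized as follows. Section II proves the growth estimate, and Section III carries out the recursion. In Section IV we describe the extractor and prove Theorem 1.

## II. Growth in Coset Graphs

Let $\mu$ be a distribution on a finite vector space over $\mathbb F_2$, and let $\mu^{*s}$ be the law of the sum of $s$ independent samples. Suppose that $\mu$ is uniform on the columns of a generator matrix of a code $\mathcal C$. Then $\mu^{*s}$ describes $s$ steps of the random walk on the coset graph of $\mathcal C^\perp$, and $\max_x\mu^{*s}(x)\ge2^{-K}$ whenever the ball of radius $s$ has at most $2^K$ vertices.

**Theorem 3.** *For every $a\in(0,1)$ there is a constant $C_a$ such that the following holds. If $\max_x\mu^{*s}(x)\ge2^{-K}$, then some affine subspace of dimension at most $1.1K$ has $\mu$-measure at least $2^{-C_aKs^{a-1}}$.*

We will use the theorem through a one-sided form of approximate duality.

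**Corollary 4.** *Let $a\in(0,1)$ and $b\ge1$. Let $X\sim\mu$ and $Y\sim\nu$ be independent in $\mathbb F_2^\rho$, and suppose that $|\mathbb E(-1)^{\langle X,Y\rangle}|\ge2^{-b}$. Then one of $\mu,\nu$ gives measure at least $2^{-C\rho^a\sqrt{\rho b}}$ to an affine subspace of codimension at least $\rho/3$, where $C$ depends only on $a$.*

*Proof:* If $\rho<40b$, a single point will do. Otherwise let $s$ be the largest even integer with $bs^2\le\rho/10$, so that $s\ge\sqrt{\rho/(40b)}$. Write $\hat\mu(y)=\mathbb E(-1)^{\langle X,y\rangle}$, and define $\hat\nu$ similarly. For independent $Z\sim\mu^{*s}$ and $Z'\sim\nu^{*s}$, Jensen's inequality gives
$$\mathbb E(-1)^{\langle Z,Z'\rangle}=\mathbb E\,\hat\nu(Z)^s\ge(\mathbb E\,\hat\nu(Z))^s=(\mathbb E\,\hat\mu(Y)^s)^s\ge2^{-bs^2}.$$
By Parseval's identity, the left-hand side is at most $2^{\rho/2}\|\mu^{*s}\|_2\|\nu^{*s}\|_2$. Hence one of $\mu^{*s},\nu^{*s}$ has an atom of mass at least $2^{-\rho/2-bs^2}\ge2^{-0.6\rho}$. Apply Theorem 3 with $K=0.6\rho$. ∎

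### A. Entropy Preliminaries

All random variables take finitely many values. The *total correlation* of $X_{[s]}=(X_1,\dots,X_s)$ given $\omega$ is
$$\mathrm{TC}(X_{[s]}\mid\omega)=\sum_iH(X_i\mid\omega)-H(X_{[s]}\mid\omega).$$
It does not increase when the variables are replaced by functions of disjoint groups of them, and it bounds the conditional mutual information between two such groups. Directly from the definition,
$$\mathrm{TC}(X_{[s]}\mid\omega,\omega')+\sum_iI(X_i;\omega'\mid\omega)=\mathrm{TC}(X_{[s]}\mid\omega)+I(X_{[s]};\omega'\mid\omega).\tag{1}$$

The entropic Ruzsa distance is $d[A;B]=H(A'+B')-\frac12H(A)-\frac12H(B)$, where $A',B'$ are independent copies of $A,B$. We use two results of [10] for variables in a vector space over $\mathbb F_2$.

- There is a subspace $V$ with $d[A;U_V]\le11\,d[A;B]$, where $U_V$ is uniform on $V$ (Theorem 1.8 there).
- For jointly distributed $A,B$, the average over $z$ of $d[(A\mid A+B=z);(B\mid A+B=z)]$ is at most $3I(A;B)+2H(A+B)-H(A)-H(B)$ (Lemma A.2 there).

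A bar will denote reduction modulo the subspace under discussion.

**Lemma 5.** *Put $\Delta=3I(A;B\mid\omega)+2H(A+B\mid\omega)-H(A\mid\omega)-H(B\mid\omega)$. There is a subspace $V$, which is a function of $(\omega,A+B)$, such that*
$$H(\bar A\mid\omega,A+B)\le22\Delta,\qquad\mathbb E\dim V\le H(A\mid\omega)+22\Delta.$$

*Proof:* For any $A$ and $V$ we have $d[A;U_V]=H(\bar A)+\frac12(\dim V-H(A))$ and $d[A;U_V]\ge\frac12|\dim V-H(A)|$. So $H(\bar A)$ and $\dim V-H(A)$ are both at most $2d[A;U_V]$. Apply the first quoted result for each value of $(\omega,A+B)$, and average using the second. ∎

### B. Nearly Independent Summands

The next lemma finds a subspace when the sum of two summands has less than the maximal entropy. It is a version, for nearly independent variables, of the entropic theorem of Cohen and Zakharov [16]. Its proof uses the fibring and endgame arguments of [10], written in the notation of Arıkan's transform [17].

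For a word $w$ in the letters $+,-$, define a linear form $Z_w$ and a tuple of linear forms $W_w$ in $2^{|w|}$ of the variables $Y_1,Y_2,\dots$. For the empty word, $Z=Y_1$ and $W$ is empty. If $(Z,W)$ and $(Z',W')$ are copies of $(Z_w,W_w)$ on disjoint sets of variables, put
$$(Z_{w+},W_{w+})=(Z+Z',\,(W,W')),\qquad(Z_{w-},W_{w-})=(Z,\,(Z+Z',W,W')).$$

**Lemma 6.** *For every $\eta\in(0,1)$ there are an integer $D$ and a constant $c\in(0,1)$ with the following property. Let $N=2^D$, let $Y_1,\dots,Y_N$ be exchangeable given $\omega$, and put*
$$\Psi(Y\mid\omega)=\sum_{|w|<D}H(Z_w,W_w\mid\omega),$$
*with the forms taken on the first $N/2$ variables. Suppose that $h_\ast=H(Y_1\mid\omega)>0$ and*
$$H(Y_1+Y_2\mid\omega)\le(2-\eta)h_\ast,\qquad\mathrm{TC}(Y_{[N]}\mid\omega)\le ch_\ast.$$
*Then there is a subspace $V$, a function of $\omega'=(\omega,Y_{N/2+1},\dots,Y_N)$, such that*
$$\mathbb E\dim V\le h_\ast/c,\qquad\Psi(\bar Y\mid\omega')\le(1-c)\Psi(Y\mid\omega).$$

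Note that $h_\ast\le\Psi(Y\mid\omega)\le4^Dh_\ast$. Also, no term of $\Psi$ increases under further conditioning or under passing to a quotient.

*Proof:* All entropies below are conditional on $\omega$. Put $\eta_0=\eta/2$, $\epsilon=\eta_0^2/1000$, $D=\lfloor8/\epsilon\rfloor+3$, and $\delta=\mathrm{TC}(Y_{[N]})$. The constant $c$ will be small in terms of $\eta$.

Let $h_w=H(Z_w\mid W_w)$. Since $h_{w+}+h_{w-}=H(Z,Z'\mid W,W')$, we have
$$2h_w-\delta\le h_{w+}+h_{w-}\le2h_w,\qquad h_{w-}\le h_w.\tag{2}$$
Take four copies $(Z^i,W^i)$ of $(Z_w,W_w)$ on disjoint variables, and let $F=(Z^1+\dots+Z^4,W^1,\dots,W^4)$. By exchangeability, each of $Z^1+Z^2$, $Z^1+Z^3$, $Z^2+Z^3$ has entropy $h_{w+-}$ given $F$. Any two of them have the same mutual information given $F$, namely
$$I_w=h_{w+-}-h_{w-+}\ge0.\tag{3}$$

*Choice of a word.* Start with the empty word, and write $h=h_w$ and $\tau=h_{w-}/h_w$ for the current word $w$. Initially $\tau\ge\eta_0$ by (2). As long as some $u\in\{w+,w-,w{+}{+}\}$ satisfies
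$$h_{u-}\ge\tau h_u+\epsilon h,\tag{4}$$
replace $w$ by $u$. Such a $u$ has $\epsilon h\le h_u\le4h$, so $\tau$ grows by at least $\epsilon/4$. Since $\tau\le1$, we stop at a word with
$$|w|\le D-3,\qquad h\ge\epsilon^{4/\epsilon}h_\ast,\qquad\tau\ge\eta_0.$$

Now (4) fails for all three words. Put $u=w+$ and $v=w{+}{-}$. Using (2) and (3), we obtain
$$I_w\le h_{w+-}+h_{w--}-2h_{w-}+\delta\le2\epsilon h+\delta,$$
$$h_v\ge h_{w-+}\ge2h_{w-}-h_{w--}-\delta\ge\tau h_u-\epsilon h-\delta,$$
$$h_{v-}\ge2h_v-h_{u+-}-\delta\ge2h_v-\tau(2h_u-h_v)-\epsilon h-\delta\ge\tau h_v-3\epsilon h-3\delta.$$
Moreover, $h_v\ge h_{w-+}\ge\tau h-\delta$. Therefore
$$h_{v-}\ge\tau^2h-3\epsilon h-4\delta.\tag{5}$$

*Choice of the subspace.* Let $(T,F)$ be a copy of $(Z_v,W_v)$ on the first half of the variables, and let $(T',F')$ be a copy on the second half. In the second copy write $T'=Z^1+Z^2$ and $E=Z^2+Z^3$. Apply Lemma 5 to $T'$ and $Z^1+Z^3$, conditionally on $F'$, with $\Delta=3I_w$. This gives $V=V(\omega,F',E)$ with
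$$H(\bar T'\mid F',E)\le66I_w,\qquad\mathbb E\dim V\le67h_v\le67\cdot2^Dh_\ast.$$
The two halves have mutual information at most $\delta$, so
$$I(T,T';E\mid F,F')\le I(T';E\mid F')+\delta=I_w+\delta.$$
Given $T+T'$ and $V$, the class $\bar T$ is determined by $\bar T'$. Consequently,
$$h_{v-}=H(T\mid T+T',F,F')\le I_w+\delta+66I_w+H(T\mid\bar T,F,F',E).$$
Together with (5), this gives
$$H(T\mid\bar T,F,F',E)\ge\tau^2h-137\epsilon h-72\delta\ge\eta_0^2h/2.$$
Finally,
$$H(\bar T,\bar F\mid\omega')\le H(\bar T,\bar F\mid F',E)\le H(T,F)-H(T\mid\bar T,F,F',E).$$
Thus the term of $\Psi$ indexed by $v$ drops by at least $\eta_0^2\epsilon^{4/\epsilon}h_\ast/2$. Since $\Psi\le4^Dh_\ast$, the lemma follows. ∎

### C. Tuples with a Constant Sum

Call a tuple $X_{[S]}$ *balanced* if it is exchangeable and its sum is constant. Suppose that its total correlation is at most $K$. A partial sum is determined both by its own terms and by the remaining terms, so
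$$H(X_1+\dots+X_t)\le K.\tag{6}$$
The numbers $p(j)=I(X_1;X_2,\dots,X_{j+1})$, $0\le j<S$, are nondecreasing and add up to the total correlation. Hence
$$p(j)\le K/(S-j).\tag{7}$$
Given $j$ of the variables, any $t$ others have total correlation $\sum_{i<t}(p(j+i)-p(j))$. This is always at most $K$, and
$$\text{it is at most }2tK/S\quad\text{if }j+t\le S/2.\tag{8}$$

For $\theta>0$ define
$$\varphi_\theta(X)=\min\{I(X;\mathsf A)+\theta\,\mathbb E\dim\mathsf A\},$$
where the minimum is over random affine subspaces $\mathsf A$, jointly distributed with $X$, that contain $X$. If a subspace $V$ is a function of $\omega$, then
$$\varphi_\theta(X)\le I(X;\omega)+\theta\,\mathbb E\dim V+\mathbb E_\omega\,\varphi_\theta(\bar X\mid\omega).\tag{9}$$
To see this, choose an optimal affine subspace for $\bar X$ given $\omega$, conditionally independent of $X$ given $(\bar X,\omega)$, and take its preimage.

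**Proposition 7.** *For every $a\in(0,1)$ there is a constant $C$ such that every balanced tuple of length $S$ and total correlation at most $K$ satisfies*
$$\varphi_\theta(X_1)\le C(S^{a-1}+\theta)K\qquad\text{for all }\theta>0.$$

*Proof:* Put $\alpha=a/3$, and take $D,N,c$ from Lemma 6 with $\eta=2-2^{1-\alpha}$. Let $B$ be a sufficiently large power of 2, depending on $a$. Assume that $K>0$. We first treat the lengths $S=B^j$ by induction on $j$. For $S=1$ the variable is constant. Let $S=Bs$.

We maintain a set of revealed variables, whose values form $\omega$, and a subspace $V=V(\omega)$. Initially nothing is revealed and $V=0$. Let $i_1$ be the least integer with $2^{i_1}\ge B^{1-\alpha}$. For $0\le i\le i_1$, an *$i$-block* is a sum of $2^is$ unrevealed variables. Let $h_i$ be its entropy modulo $V$ given $\omega$. For $i<i_1$, let $\Psi_i$ be the potential of Lemma 6 for disjoint $i$-blocks modulo $V$. Put
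$$u_i=KB^\alpha(2^i/B)^{1-\alpha}.$$
By (6), $h_{i_1}\le K\le u_{i_1}$.

Suppose that $h_i>u_i$ for some $i$, and take the largest such $i$. Then $h_{i+1}\le u_{i+1}<2^{1-\alpha}h_i$. By (8), $N$ disjoint $i$-blocks have conditional total correlation at most
$$2N2^iK/B\le2NB^{-\alpha}u_i\le ch_i.$$
Apply Lemma 6 to these blocks in the quotient by $V$, which for each $\omega$ we identify with a complement of $V$. Reveal the variables of the last $N/2$ blocks, and enlarge $V$ by the subspace obtained. This multiplies $\Psi_i$ by at most $1-c$ and increases no other $\Psi_{i'}$. It adds at most $K/c$ to $\mathbb E\dim V$.

Initially $\Psi_i\le4^DK$, and a step at scale $i$ requires $\Psi_i>u_i\ge K/B$. So there are at most $M=1+c^{-1}\log(4^DB)$ steps at each scale. Altogether they involve at most $4MNB^{1-\alpha}s\le S/4$ variables, which justifies the use of (8). When the process stops,
$$h_0\le KB^{2\alpha-1},\qquad\mathbb E\dim V\le C_1K,$$
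where $C_1$ depends only on $a$.

Number the variables so that $X_1,\dots,X_s$ are unrevealed, and let $Y$ be their sum. Given $(\omega,\bar Y)$, the tuple $\bar X_{[s]}$ is balanced. By (1) and (8), both its average total correlation and $s\,I(X_1;\bar Y\mid\omega)$ are at most
$$K'=2K/B+h_0\le3B^{2\alpha-1}K\le\tfrac12B^{a-1}K.$$
Now (7), (9) and the induction hypothesis give
$$\varphi_\theta(X_1)\le\frac{2K}S+\frac{K'}s+\theta C_1K+C(s^{a-1}+\theta)K'\le C(S^{a-1}+\theta)K,$$
provided that $C\ge\max(2B+4,\,2C_1)$.

For general $S$, let $s$ be the largest power of $B$ not exceeding $S$, and condition on $S-s$ of the variables. By (7), this adds at most $K/s$ in (9), and only changes the constant. ∎

### D. Proof of Theorem 3

Let $C$ be the constant of Proposition 7, and put $M=\lceil10(224+226C)\rceil$. Since $\max_x\mu^{*s}(x)$ is nonincreasing in $s$, we may assume that $s$ is a power of 2. If $s<4^M$, a single point will do, so assume that $s\ge4^M$.

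Condition $s$ independent samples from $\mu$ on the most likely value of their sum. The resulting tuple $X_{[s]}$ is balanced, and its Kullback–Leibler divergence from $\mu^{\otimes s}$ is at most $K$. This divergence equals $\mathrm{TC}(X_{[s]})+s\,\mathrm{KL}(X_1\|\mu)$. Hence
$$\mathrm{TC}(X_{[s]})\le K,\qquad\mathrm{KL}(X_1\|\mu)\le K/s.$$

Let $h(t)=H(X_1+\dots+X_t)$. By (6), some $t=s/2^i$ with $M<i\le2M$ satisfies $h(2t)-h(t)\le K/M$. By (8), $\mathrm{TC}(X_{[2t]})\le K/M$.

Let $Y$ be the sum of the first $t$ variables, and let $Y'$ be the sum of the next $t$. Lemma 5 applies with $\Delta\le5K/M$. It gives $V=V(Y+Y')$ such that
$$H(\bar Y\mid Y+Y')\le110K/M,\qquad\mathbb E\dim V\le K+110K/M.$$
Furthermore,
$$I(X_{[t]};Y+Y')=h(2t)-h(t)+I(Y';X_{[t]})\le2K/M.$$
Put $\omega=(Y+Y',\bar Y)$. Given $\omega$, the tuple $\bar X_{[t]}$ is balanced. By (1), its average total correlation and $t\,I(X_1;\omega)$ are both at most $113K/M$. With $\theta=t^{a-1}$, inequality (9) and Proposition 7 yield
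$$\varphi_\theta(X_1)+\mathrm{KL}(X_1\|\mu)\le\theta K\Big(1+\frac{224+226C}M\Big)\le1.1\,\theta K.$$

Let $\mathsf A$ attain $\varphi_\theta(X_1)$. The law of $X_1$ given $\mathsf A$ is supported on $\mathsf A$, so
$$\mathbb E\log\frac1{\mu(\mathsf A)}\le I(X_1;\mathsf A)+\mathrm{KL}(X_1\|\mu).$$
Thus some value of $\mathsf A$ satisfies $\log(1/\mu(\mathsf A))+\theta\dim\mathsf A\le1.1\,\theta K$. Since $\theta\le4^Ms^{a-1}$, the theorem follows. ∎

## III. Recursive Shortening of Sources

Let $Q:\mathbb F_2^n\to\mathbb F_2^t$ be a quadratic map with $Q(0)=0$, and let
$$\beta(x,y)=Q(x+y)+Q(x)+Q(y)$$
be its bilinear polar map. For $\lambda\in\mathbb F_2^t$ write $Q_\lambda=\langle\lambda,Q\rangle$ and $\beta_\lambda=\langle\lambda,\beta\rangle$.

**Definition 3.** A rectangle $A\times B$ is *$b$-regular with directions $U,V$* if $A$ and $B$ lie in cosets of the subspaces $U$ and $V$, respectively, and
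$$\big|\mathbb E_{x\in A,\,y\in B}(-1)^{Q_\lambda(x+y)}\big|\le2^{-b}$$
for every $\lambda$ such that $\beta_\lambda$ is not identically zero on $U\times V$.

The next theorem is the analogue of the shortening recursion in [1]. The greedy partition in its proof is similar to the density-restoring partitions of [18].

**Theorem 8.** *Let $a\in(0,1)$ and $b\ge1$, and let $A,B\subset\mathbb F_2^n$ be nonempty. Apart from a fraction $O(2^{-b}t\log n)$ of its points, $A\times B$ is a disjoint union of $b$-regular rectangles $A'\times B'$ with $|A'|\ge2^{-\Delta}|A|$ and $|B'|\ge2^{-\Delta}|B|$, where*
$$\Delta=O_a\big((n^a\sqrt{ntb}+tb)\log n\big).$$

*Proof:* Given subspaces $U,V$, let $\rho(\lambda)$ be the rank of $\beta_\lambda$ on $U\times V$. Put
$$\kappa(\rho)=Cn^a\sqrt{\rho(b+2)}+b+2,$$
with $C$ from Corollary 4. Call a nonempty subset $A_0$ of a coset of $U$ *reducible* if there are $\lambda$ with $\rho=\rho(\lambda)>0$ and a subspace $U'\subset U$ such that:

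- $U'$ contains the left kernel of $\beta_\lambda$ on $U\times V$, and has codimension at least $\rho/3$ in $U$;
- some coset of $U'$ contains at least $2^{-\kappa(\rho)}|A_0|$ points of $A_0$.

Reducibility of a subset of a coset of $V$ is defined symmetrically.

If neither $A_0$ nor $B_0$ is reducible, then $A_0\times B_0$ is $b$-regular. Indeed, suppose that some $\lambda$ of rank $\rho>0$ violates Definition 3. On the product of the two cosets we can write
$$Q_\lambda(x+y)=\langle\pi(x),\pi'(y)\rangle+f(x)+g(y).$$
Here $\pi,\pi'$ are affine surjections onto $\mathbb F_2^\rho$ whose fibers are cosets of the two kernels, and $f,g$ are Boolean functions. Split $A_0$ and $B_0$ by the values of $f$ and $g$. For one of the four pairs of parts, the two relative sizes and the absolute bias of $\langle\pi,\pi'\rangle$ have product at least $2^{-b-2}$. By Corollary 4, one of $A_0,B_0$ is then reducible.

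We build a tree of states $(A',B',U,V)$, starting from $(A,B,\mathbb F_2^n,\mathbb F_2^n)$. Each state is processed as follows.

1. While the remaining part of $A'$ is reducible and has size at least $2^{-b}|A'|$, remove its intersection $A_i$ with the coset from the definition. Create the child $(A_i,B',U',V)$.
2. Let $A_0$ be what remains. If $|A_0|<2^{-b}|A'|$, discard $A_0\times B'$ and stop. Otherwise treat $B'$ in the same way, creating children $(A_0,B_i,U,V')$.
3. Let $B_0$ be what remains. If $|B_0|<2^{-b}|B'|$, discard $A_0\times B_0$. Otherwise output it as a $b$-regular rectangle.

Each state discards at most a fraction $2^{1-b}$ of its rectangle. Passing to a child shrinks each side by a factor of at most $2^{\kappa(\rho)+b}$.

It remains to count the steps on a path of the tree. For $r$ a power of 2, say that a step has *scale* $r$ if $r/2<\rho\le r$. There are at most $\log n+2$ scales. Let $\Lambda_r$ be the span of all $\lambda$ with $\rho(\lambda)\le r$. Let $P_r$ be the space of functionals on $U$ spanned by the $\beta_\lambda(\cdot,v)$ with $\lambda\in\Lambda_r$ and $v\in V$. Define $P_r'$ on $V$ symmetrically, and put
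$$\Phi_r=\dim P_r+\dim P_r'+2r(t-\dim\Lambda_r).$$
The space $\Lambda_r$ has a basis of forms of rank at most $r$, so $0\le\Phi_r\le2rt$.

When $U$ or $V$ shrinks, $\Lambda_r$ can only grow. Each new dimension of $\Lambda_r$ adds at most $r$ to each of $\dim P_r$ and $\dim P_r'$, so $\Phi_r$ never increases. A step of scale $r$ passes to the common kernel of more than $r/6$ independent functionals in $P_r$ or in $P_r'$. It therefore lowers both $\Phi_r$ and $\dim U+\dim V$ by more than $r/6$.

Thus a path has at most $12\min(t,n/r)$ steps of scale $r$, and the depth of the tree is $O(t\log n)$. This gives the bound on the discarded fraction. Since $\min(t,n/r)\sqrt r\le\sqrt{nt}$, summing $\kappa(r)+b$ over the steps gives the bound on $\Delta$. ∎

## IV. The Extractor

The extractor has the form $\mathrm{Ext}(x)=\mathrm{Merge}(Q(x))$, where $Q$ is a quadratic map and $\mathrm{Merge}$ makes few adaptive linear queries. Assume that $n$ is large, and put
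$$k=\lfloor n^{4/5+\gamma}\rfloor,\quad h=10\lfloor k/20\rfloor,\quad L_0=\lfloor80n/h\rfloor+1,\quad w=\lceil n^{\gamma/10}\rceil,\quad e=\lceil\log82n\rceil.$$
Let $\sigma_0$ be the least even integer with $2^{\sigma_0/2}>w^3e$, and let $L$ be the least power of 2 that is at least $L_02^{\sigma_0}$. Finally, put $m=3Lw$ and $t=L_0me$. Then
$$m=O(L_0w^7\log^2n)=o(n^{1/5}),\qquad tm=o(n^{3/5}).\tag{10}$$
Binary vectors will be identified with polynomials over $\mathbb F_2$.

### A. The Quadratic Map

Let $\mathbb F=\mathbb F_{2^e}$, and let $g$ be a primitive element. Its order is at least $81n\ge L_0h$. For $0\le j<L_0$ put
$$E_j(x)=\big(x(g^{jh}),x(g^{jh+1}),\dots,x(g^{jh+h-1})\big)\in\mathbb F^h.$$
Writing $E_j(x)=(a_1,\dots,a_{h/2},a_1',\dots,a'_{h/2})$, define
$$Q_{j,i}(x)=\sum_{l=1}^{h/2}g^{il}a_la_l',\qquad0\le i<m.$$
The map $Q=(Q_{j,i})$ consists of $L_0$ blocks of $m$ symbols of $\mathbb F$. We view it as a quadratic map into $\mathbb F_2^t$.

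**Lemma 9.** *Let $U,V\subset\mathbb F_2^n$ be subspaces of dimension at least $h$, and let $S$ be the $\mathbb F_2$-span of $\beta(U\times V)$. Then $\dim S\ge m$. For some $j$, the projection of $S$ on the first $w$ symbols of block $j$ has dimension at least $w$.*

*Proof:* We begin with the folded Wronskian argument of Guruswami and Kopparty [19]; see also [20]. Let $r=0.8h$, and choose $f_1,\dots,f_r\in U$ of distinct degrees. The polynomial
$$\det\big(f_i(g^lT)\big)_{i\in[r],\;0\le l<r}$$
has degree less than $rn$. It is nonzero, because its leading coefficient is a Vandermonde determinant in the distinct elements $g^{\deg f_i}$.

Let $d_j$ be the dimension of the kernel of $E_j$ on the $\mathbb F$-span of the $f_i$. The determinant vanishes to order at least $d_j$ at each of the points $g^{jh},\dots,g^{jh+h-r}$. Hence $\sum_jd_j\le4n$, and at most $40n/h$ indices have $d_j>0.1h$. The same holds for $V$. So for some $j$, the $\mathbb F$-spans of $E_j(U)$ and $E_j(V)$ both have dimension at least $0.7h$.

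Consider a nonzero $\mathbb F$-linear combination of $Q_{j,0},\dots,Q_{j,m-1}$. It equals $\sum_lP(g^l)a_la_l'$ for a nonzero polynomial $P$ of degree less than $m$. Its polar form on $\mathbb F^h$ therefore has rank greater than $h-2m>0.6h$. Such a form cannot vanish on a product of two subspaces of codimension at most $0.3h$ each.

Consequently, the projection of $S$ on block $j$ spans $\mathbb F^m$ over $\mathbb F$. Both claims follow. ∎

### B. Merging the Blocks

The merging procedure follows Rao's extractor for affine somewhere-random sources [21]. We give the details because we need to count its queries. It has two ingredients.

The first is Bourgain's theorem [22]. For every $\delta>0$ there is a polynomial-time function from $N$ bits to $\Omega(N)$ bits whose output is $2^{-\Omega(N)}$-close to uniform when the input is uniform on an affine subspace of dimension at least $\delta N$. We take $N=2w$ and $\delta=1/8$. Truncating the output gives a function $\mathrm{Aff}:\mathbb F_2^{2w}\to\mathbb F_{2^\sigma}$, where $\sigma=\Omega(w)$ is even and $\sigma\le w$.

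The second is a linear condenser based on the determinant argument of Gabizon and Raz [23]. For even $\sigma'\le w$ and $\alpha\in\mathbb F_{2^{\sigma'}}$, put $\ell=\lfloor w/\sigma'\rfloor$ and
$$\Gamma_\alpha(z)=\big(z(\alpha),z(\alpha^3),\dots,z(\alpha^{2\ell-1})\big),$$
padded with zeros to $w$ bits. This map is $\mathbb F_2$-linear.

**Lemma 10.** *If $S\subset\mathbb F_2^{n'}$ is a subspace of dimension at least $w$, then $\dim\Gamma_\alpha(S)\ge w/4$ for all but a fraction $n'w^22^{-\sigma'/2}$ of the elements $\alpha\in\mathbb F_{2^{\sigma'}}$.*

*Proof:* Let $r=\ell\sigma'/2$, so that $w/4\le r\le w$. Choose $z_1,\dots,z_r\in S$ of distinct degrees. Let $f$ range over the $r$ distinct integers $(2i-1)2^l$, where $i\in[\ell]$ and $0\le l<\sigma'/2$.

By the rearrangement inequality, the expansion of $\det(z_j(T^f))_{j,f}$ has a unique term of largest degree. So this polynomial is nonzero, and its degree is less than $n'\ell^22^{\sigma'/2}$.

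Suppose that $\alpha$ is not a root. If an $\mathbb F_2$-linear combination $z$ of the $z_j$ lies in the kernel of $\Gamma_\alpha$, then $z(\alpha^f)=z(\alpha^{2i-1})^{2^l}=0$ for all $f$. Hence $z=0$. ∎

On input $z\in\mathbb F_2^t$, the function $\mathrm{Merge}$ works in $\log L$ rounds. It keeps a list of linear maps $\mathbb F_2^t\to\mathbb F_2^w$.

1. The initial list has one map for each block $j$ and each $\alpha\in\mathbb F_{2^{\sigma_0}}$. This map applies $\Gamma_\alpha$ to the first $w$ symbols of block $j$. The list is padded with zero maps to length $L$.
2. In a round, evaluate all maps $M_1,M_2,\dots$ of the list at $z$, and compute $\alpha_i=\mathrm{Aff}(M_{2i-1}z,M_{2i}z)$.
3. If the list has length 2, output $\alpha_1$. Otherwise the next list consists of the maps $\Gamma_{\alpha_i}$, applied to all of $z$.

In total, fewer than $2Lw$ linear functionals of $z$ are queried.

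**Lemma 11.** *Let $S$ satisfy the conclusions of Lemma 9, and let $Z$ be uniform on a coset of $S$. Then $\mathrm{Merge}(Z)$ is $2^{-\Omega(w)}$-close to uniform.*

*Proof:* Given the answers before round $r$, the vector $Z$ is uniform on a coset of the subspace $S_r\subset S$ on which all earlier maps vanish. We have $\dim S_r\ge m-2Lw\ge w$. Call a map of round $r$ *good* if it has rank at least $w/4$ on $S_r$. By Lemma 10 and the choice of $\sigma_0$, round 1 has a good map.

Fix a history before round $r$ for which $M_{2i-1}$ or $M_{2i}$ is good. The pair $(M_{2i-1}Z,M_{2i}Z)$ is uniform on an affine subspace of dimension at least $w/4$. So $\alpha_i$ is $2^{-\Omega(w)}$-close to uniform.

The subspace $S_{r+1}$ depends on the maps of round $r$ but not on their values, so it is already fixed by the history. By Lemma 10, $\Gamma_{\alpha_i}$ is good in round $r+1$ except with probability
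$$2^{-\Omega(w)}+tw^22^{-\sigma/2}=2^{-\Omega(w)}.$$
A union bound over the $\log L$ rounds completes the proof. ∎

### C. Proof of Theorem 1

The function $\mathrm{Ext}$ is computable in polynomial time. The element $g$ can be found by exhaustive search, and the binary fields can be constructed deterministically [24].

A source of min-entropy at least $k$ is a convex combination of uniform distributions on sets of size $2^k$. So let $X,Y$ be uniform on such sets $A,B$. Apply Theorem 8 with $b=m$ and $a=\gamma/2$. By (10),
$$\Delta=O(n^{4/5+\gamma/2}\log n)\le k/2,$$
and the discarded fraction is $2^{-\Omega(w)}$. It suffices to treat $(X,Y)$ uniform on one of the $m$-regular rectangles, with directions $U,V$. Both of its sides have at least $2^{k/2}$ points. Hence $\dim U,\dim V\ge h$, and Lemma 9 applies to the span $S$ of $\beta(U\times V)$.

Let $Z=Q(X+Y)$, and let $Z'$ be the sum of $Z$ and an independent uniform element of $S$. The law of $Z'$ is a mixture of uniform distributions on cosets of $S$. By Lemma 11, $\mathrm{Merge}(Z')$ is $2^{-\Omega(w)}$-close to uniform.

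If $\lambda\perp S$, then $\langle\lambda,Z\rangle=\langle\lambda,Z'\rangle$. Otherwise $\langle\lambda,Z'\rangle$ is unbiased and $\beta_\lambda$ is nonzero on $U\times V$. By regularity, in both cases
$$\big|\mathbb E(-1)^{\langle\lambda,Z\rangle}-\mathbb E(-1)^{\langle\lambda,Z'\rangle}\big|\le2^{-m}.$$

The preimage under $\mathrm{Merge}$ of any set of outputs is a disjoint union of at most $2^{2Lw}$ affine subspaces, one for each sequence of answers. The Fourier coefficients of the indicator of an affine subspace have absolute values summing to 1. Therefore $\mathrm{Merge}(Z)$ and $\mathrm{Merge}(Z')$ are at distance at most $2^{2Lw-m}=2^{-Lw}$. This proves Theorem 1.

Corollary 2 follows by applying the theorem in length $2n$ with $\gamma/2$ in place of $\gamma$. ∎

**Remark.** The exponent $4/5$ arises because $t\approx(n/k)^2$ and $b\approx n/k$, while Theorem 8 requires $k\gg\sqrt{ntb}$. We do not obtain negligible error for smaller entropy, and in particular not for polylogarithmic entropy. At constant entropy rate, the error in [11] is smaller than ours.
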